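# Generic global regularity for the three-dimensional inhomogeneous Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional inhomogeneous incompressible Navier–Stokes equations are globally well posed for an open and dense set of initial data, with no smallness or symmetry assumption. For every initial velocity in $H^1$, one can lower the initial density on a set of volume at most $\varepsilon$ so that the strong solution is global and $\sup_t\|\nabla u(t)\|_{L^2}=O(1/\varepsilon)$. The equations, the initial velocity and the body force are unchanged, and no vacuum is created. It follows that finite-energy weak solutions are unique for Baire-generic data. For axisymmetric flows without swirl, generic regularity holds within any prescribed bounds $0<m\le\rho_0\le M$. This removes the smallness condition of Abidi and Zhang for generic densities.

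## 1. Introduction

Let $\Omega$ be $\mathbb R^3$ or a bounded smooth domain in $\mathbb R^3$. We study

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,\\
\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=\rho f,\\
u|_{\partial\Omega}=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{cases}\tag{INS}
$$

The force $f\in C_c^\infty([0,\infty)\times\overline\Omega)$ is fixed throughout. The main case is $f=0$.

Let $V=\{v\in H_0^1(\Omega)^3:\operatorname{div}v=0\}$, and let $L^2_\sigma$ be its closure in $L^2$. Fix $M>0$ and set

$$
\mathcal D=\{\rho\in L^\infty(\Omega):\ 0\le\rho\le M,\ \ |\{\rho<m\}|<\infty\text{ for some }m>0\}.
$$

The last condition is automatic on bounded domains. The metric $\min\{1,\|\rho-\rho'\|_{L^1}\}$ makes $\mathcal D$ complete.

Each $(\rho_0,u_0)\in\mathcal D\times V$ generates a unique maximal strong solution (Section 2). We denote by $\mathcal G$ the set of data for which this solution is global.

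### 1.1. Known results

Global finite-energy weak solutions exist by the work of Kazhikhov, Simon [Si] and Lions [L]. Local strong solutions go back to Ladyzhenskaya and Solonnikov [LS]. They exist also with vacuum and for merely bounded densities [CK, Li, PZZ, DM].

The known global regularity theorems in these domains are perturbative.

- **Small velocity.** After [PZZ, DM, Z], Hao, Shao, Wei and Zhang [HSWZ] treated arbitrary bounded densities with $u_0$ small in $\dot H^{1/2}$. Hu, Nguyen, Shao, Wei, Zhang and Zhang [HN] obtained global solutions for $C^2$ densities close to a constant and $u_0\in L^2$ small in $BMO^{-1}$.
- **Perturbations of global solutions.** See Abidi, Gui and Zhang [AGZ].
- **Axial symmetry.** At constant density, axisymmetric flows without swirl are globally regular [La, UY]. Abidi and Zhang [AZ] extended this to variable density when $\|(\rho_0^{-1}-1)/r\|_{L^\infty}$ is small in terms of the velocity. Here $r$ is the distance to the axis. See [CFZ] for an extension with swirl.

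For the homogeneous equations, Fursikov [F] proved global solvability for a generic *force* in a weak topology; see also [Se]. That theorem modifies the equation at positive times. I know of no earlier theorem giving global regularity for a dense set of *initial data* with the force fixed.

In the other direction, OpenAI [O] has announced blowup for $\Omega=\mathbb R^3$, $\rho\equiv1$, $u_0=0$ and a certain $f\in C_c^\infty$; see also [CIV, LR]. We do not use this result.

### 1.2. New results

**Theorem 1 (global regularity after a small change of density).** Let $u_0\in V$. There is $K=K(\Omega,M,f,\|u_0\|_{H^1})$ with the following property. For every $\rho_0\in\mathcal D$ and $0<\varepsilon\le1$ there is a density $\tilde\rho_0$ with

$$
\min\{\rho_0,\varepsilon^2/K\}\le\tilde\rho_0\le\rho_0,\qquad |\{\tilde\rho_0\ne\rho_0\}|\le\varepsilon,
$$

such that the strong solution with data $(\tilde\rho_0,u_0)$ is global and

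$$
\sup_{t>0}\|\nabla u(t)\|_{L^2}\le K/\varepsilon .
$$

**Theorem 2 (generic global regularity).**

1. $\mathcal G$ is open and dense in $\mathcal D\times V$. For **every** $u_0\in V$, the set $\{\rho_0:(\rho_0,u_0)\in\mathcal G\}$ is open and dense in $\mathcal D$.
2. For all $\rho_0$ in a dense $G_\delta$ subset of $\mathcal D$, the set $\{u_0:(\rho_0,u_0)\in\mathcal G\}$ is open and dense in $V$.
3. Given $(\rho_0,u_0)\in\mathcal D\times V$ and $\varepsilon>0$, there is $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta<1$ and $|\operatorname{supp}\zeta|<\varepsilon$ such that $((1-\zeta)\rho_0,u_0)\in\mathcal G$.
4. There is also a finite union $F$ of disjoint closed balls with $|F|<\varepsilon$ such that $(\rho_0\mathbf 1_{\Omega\setminus F},u_0)\in\mathcal G$.

For $\rho_0\equiv1$, part 4 says that any Navier–Stokes flow becomes globally regular once finitely many suitably placed vacuum bubbles, of arbitrarily small total volume, are inserted at time zero. Granting [O], "open and dense" cannot be replaced by "all" in the class of forces considered here.

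**Theorem 3 (generic uniqueness of weak solutions).** For all data in a dense $G_\delta$ subset of $\mathcal D\times L^2_\sigma$, any two global weak solutions satisfying the energy inequality coincide.

In Theorem 1 the density contrast may grow as $\varepsilon\to0$. In the setting of [AZ] this can be avoided.

**Theorem 4 (axisymmetric flows, fixed density bounds).** Let $\Omega=\mathbb R^3$, $f=0$ and $0<m\le\rho_*\le M$. Let $u_0\in V$ be axisymmetric without swirl, and let $\mathcal A$ be the set of axisymmetric densities with values in $[m,M]$.

1. Suppose $\rho_0\in\mathcal A$ and $(\rho_0-\rho_*)/r$ is bounded outside some ball. For every $\varepsilon>0$ there is $\tilde\rho_0\in\mathcal A$, lying pointwise between $\rho_0$ and $\rho_*$, with $|\{\tilde\rho_0\ne\rho_0\}|<\varepsilon$ and $(\tilde\rho_0,u_0)\in\mathcal G$.
2. The set $\{\rho_0\in\mathcal A:(\rho_0,u_0)\in\mathcal G\}$ is open and dense in $\mathcal A$ for the $L^1_{\rm loc}$ topology.

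With $\rho_*=1$, part 1 applies to every density in the class of [AZ], however large $\|(\rho_0^{-1}-1)/r\|_{L^\infty}$ is. The density $\tilde\rho_0$ stays in that class.

**Scope.** These are genericity theorems. They do not decide regularity for a given datum. In particular, they do not settle the unforced constant-density problem, or the axisymmetric problem for every density. The perturbation depends on $u_0$. It is small in measure, hence in every $L^q$ with $q<\infty$, but need not be small in $L^\infty$.

### 1.3. The idea

A bound $\rho|u|^2\le M\lambda^2$ closes the $H^1$ estimate. Since density is constant along trajectories, we can enforce this bound through the initial data. We give the particle starting at $y$ the density

$$
\tilde\rho_0(y)=\min\Big\{\rho_0(y),\ \frac{M\lambda^2}{S(y)^2}\Big\},
$$

where $S(y)$ is the largest speed that this particle *will* attain. The definition is circular, and we resolve it by the Schauder–Tychonoff theorem.

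It remains to show that few particles are modified. The danger is that a particle is fast only because it was made light. However, the $H^1$ estimate controls $\sqrt\rho$ times the acceleration, and a modified particle has $\sqrt\rho=\sqrt M\lambda/S$. Accelerating to speed $S$ therefore has a weighted cost that does not degenerate as $S\to\infty$. This bounds the modified volume by $O(1/\lambda)$.

Sections 2 and 3 develop the local theory by known methods, in the uniform form that we need. The main argument is in Section 4.

## 2. Local theory

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, $\mathbb P$ for the Leray projector, and $\dot u=u_t+u\cdot\nabla u$. Unless stated otherwise, constants $c,C$ depend only on $\Omega,M,f$. Set

$$
N=\|\nabla u\|_2,\qquad H=\|\mathbb P\Delta u\|_2,\qquad Q=\|\sqrt\rho\,u_t\|_2,\qquad R=\|\nabla u_t\|_2 .
$$

For $u\in V\cap H^2$, the Sobolev and Stokes estimates [G] give

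$$
\|u\|_6\le CN,\qquad \|\nabla^2u\|_2+\|\nabla u\|_6\le CH,\qquad \|u\|_\infty+\|\nabla u\|_3\le C(NH)^{1/2}.\tag{2.1}
$$

If $-\Delta u+\nabla p=F\in L^2\cap L^6$, they also give

$$
H\le\|F\|_2,\qquad \|\nabla u\|_\infty\le CH^{1/2}\|F\|_6^{1/2}.\tag{2.2}
$$

By Hölder's inequality,

$$
\|v\|_2\le m^{-1/2}\|\sqrt\rho\,v\|_2+|\{\rho<m\}|^{1/3}\|v\|_6 .\tag{2.3}
$$

### 2.1. Definitions and existence

A **weak solution** on $[0,T]$ is a pair $(\rho,u)$ such that:

- $0\le\rho\le M$, $\rho$ is weak-$*$ continuous in time, $u\in L^2(0,T;V)$, and $\sqrt\rho\,u\in L^\infty(0,T;L^2)$;
- (INS) holds in conservative form, with its initial data, in the sense of distributions (using solenoidal test fields for the momentum equation);
- for almost every $t$,

$$
\frac12\|\sqrt\rho\,u(t)\|_2^2+\int_0^tN^2\le\frac12\|\sqrt{\rho_0}\,u_0\|_2^2+\int_0^t\!\!\int\rho f\cdot u .\tag{2.4}
$$

In particular, $\mathbb P(\rho u)$ is weakly continuous in $L^2$, with initial value $\mathbb P(\rho_0u_0)$. From (2.4),

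$$
\|\sqrt\rho\,u(t)\|_2^2\le\mathcal E,\qquad \int_0^TN^2\le\mathcal E,\qquad\text{where }\ \mathcal E:=1+M\big(\|u_0\|_2+\|f\|_{L^1L^2}\big)^2.\tag{2.5}
$$

A **strong solution** on $[0,T]$ is a weak solution with

$$
\begin{gathered}
u\in L^\infty V\cap L^2H^2,\qquad \sqrt\rho\,u_t\in L^2L^2,\qquad \nabla u\in L^1L^\infty,\\
\sqrt t\,u\in L^\infty H^2,\qquad \sqrt t\,u_t,\ \sqrt t\,\dot u\in L^2H_0^1 .
\end{gathered}
$$

Its flow $X_t$ consists of measure-preserving bi-Lipschitz maps, and $\rho(t)\circ X_t=\rho_0$. The function $N$ is continuous for $t>0$. On $[s,T]\times\Omega$ with $s>0$, the map $(t,y)\mapsto(t,X_t(y))$ is bi-Lipschitz. Hence the chain rule gives $\partial_t(u\circ X_t)=\dot u\circ X_t$.

Testing the momentum equation with $u_t$ gives

$$
Q^2+\frac12\frac d{dt}N^2=\int\rho(f-u\cdot\nabla u)\cdot u_t.
$$

Together with (2.2), this yields

$$
\frac d{dt}N^2+c\big(Q^2+H^2+\|\sqrt\rho\,\dot u\|_2^2\big)\le C\|\sqrt\rho\,u\cdot\nabla u\|_2^2+C\|f\|_2^2 .\tag{2.6}
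$$

Since $\|u\cdot\nabla u\|_2^2\le CN^3H$, we also have

$$
\frac d{dt}N^2+c(Q^2+H^2)\le CN^6+C\|f\|_2^2,\qquad H\le C(Q+N^3+1).\tag{2.7}
$$

**Lemma 2.1.** There is $c_0\in(0,1]$, depending only on $\Omega,M,f$, with the following property. If $(\rho_0,u_0)\in\mathcal D\times V$ and $A\ge\max\{1,\|\nabla u_0\|_2\}$, there is a strong solution on $[0,\tau_A]$, where $\tau_A=c_0A^{-4}$. It satisfies $N\le2A$ and

$$
\sup_{t\le\tau_A}t(Q^2+H^2)+\int_0^{\tau_A}(Q^2+H^2+tR^2)\,dt\le CA^2,\qquad \int_0^{\tau_A}\|\nabla u\|_\infty\,dt\le C(A).\tag{2.8}
$$

*Proof.* We use the standard construction [CK, Li, DM] and check the dependence of the constants. On a bounded domain, approximate $\rho_0$ by smooth positive densities and use the semi-Galerkin scheme with Stokes eigenfunctions. For $\mathbb R^3$, exhaust by balls; by scaling, the constants in (2.1) are independent of the radius.

The approximate solutions satisfy (2.7). For small $c_0$ this gives $N\le2A$ and $\int_0^{\tau_A}(Q^2+H^2)\le CA^2$. Differentiating the momentum equation in time and testing with $u_t$ gives

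$$
\frac12\frac d{dt}Q^2+R^2=-\int\rho u\cdot\nabla\big[(\dot u-f)\cdot u_t\big]+\int\rho(f_t-u_t\cdot\nabla u)\cdot u_t .
$$

By (2.1),

$$
\int\rho\big(|u||u_t||\nabla u_t|+|u_t|^2|\nabla u|\big)\le C(NH)^{1/2}QR,
$$

$$
\int\big(|u||\nabla u|^2|u_t|+|u|^2|\nabla^2u||u_t|+|u|^2|\nabla u||\nabla u_t|\big)\le CN^2HR.
$$

The terms containing $f$ are at most $C(1+N)R$. Therefore

$$
\frac d{dt}Q^2+R^2\le C\big(NH\,Q^2+N^4H^2+1+N^2\big).
$$

Multiply by $t$ and apply Gronwall's lemma, using $\int_0^{\tau_A}NH\le CA^2\tau_A^{1/2}\le C$. With (2.7), this proves the first bound in (2.8).

These bounds allow passage to the limit by the usual compactness argument [L, Chapter 2]. On $\mathbb R^3$, the unweighted $L^2$ norms of the limit are controlled by (2.3), since $|\{\rho(t)<m\}|$ is conserved [DL].

For the limit, $\|\nabla\dot u\|_2\le R+CN^{1/2}H^{3/2}$, so $\int_0^{\tau_A}t\|\nabla\dot u\|_2^2\le C(A)$. Apply (2.2) with $F=\rho(f-\dot u)$:

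$$
\int_0^{\tau_A}\|\nabla u\|_\infty\le C\Big(\int_0^{\tau_A} H^2\Big)^{1/4}\Big(\int_0^{\tau_A} t\|F\|_6^2\Big)^{1/4}\Big(\int_0^{\tau_A} t^{-1/2}\Big)^{1/2}\le C(A).\qquad\square
$$

The next lemma deals with the initial trace in the presence of vacuum.

**Lemma 2.2.** For a strong solution there are $s_j\downarrow0$ and $v\in V$ such that $u(s_j)\to v$ in $L^2$ and $\rho_0v=\rho_0u_0$. Equality holds in (2.4) for every $t>0$.

*Proof.* The family $U(s)=u(s)\circ X_s$ is bounded in $H^1$, and $\partial_s(\sqrt{\rho_0}\,U)\in L^2L^2$. Thus $U(s)$ converges in $L^2(\{\rho_0\ge m\})$ as $s\to0$. On the finite-measure set $\{\rho_0<m\}$ it is precompact in $L^2$, by Rellich's theorem and the $L^6$ bound. Hence $U(s_j)\to v$ in $L^2$ along a sequence.

The maps $X_s$ preserve measure and tend uniformly to the identity. So $u(s_j)\to v$ as well, and $v\in V$. Weak continuity gives $\mathbb P(\rho_0v)=\mathbb P(\rho_0u_0)$. Pairing with $v-u_0$ gives $\rho_0(v-u_0)=0$. Finally, write the energy identity on $[s_j,t]$ and let $j\to\infty$. $\square$

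### 2.2. Weak–strong stability

We use the relative energy and estimate the density difference by duality; compare [CSV, HSWZ].

**Proposition 2.3.** Let $(\bar\rho,\bar u)$ be a strong solution and $(\rho,u)$ a weak solution on $[0,T]$.

1. If their data agree, then the solutions agree.
2. If $\operatorname{ess\,inf}\bar\rho_0>0$, then
$$
\int_0^T\|\nabla(u-\bar u)\|_2^2\le\bar C\big(\|u_0-\bar u_0\|_2^2+\|\rho_0-\bar\rho_0\|_3^2\big),
$$
where $\bar C$ is independent of $(\rho,u)$.

*Proof.* Put $w=u-\bar u$, $w_0=u_0-\bar u_0$ and $b=f-\bar u_t-\bar u\cdot\nabla\bar u$. Take $s_j$ from Lemma 2.2, applied to $\bar u$.

On $[s_j,t]$, test the weak momentum equation with $\bar u$, the weak continuity equation with $|\bar u|^2/2$, and the strong momentum equation with $w$. Combine these identities with (2.4) and let $j\to\infty$. In both cases $\rho_0$ vanishes wherever $\bar\rho_0$ does, so Lemma 2.2 identifies the initial terms. We obtain

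$$
\frac12\|\sqrt\rho\,w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\le\frac12\|\sqrt{\rho_0}\,w_0\|_2^2+\int_0^t\|\nabla\bar u\|_\infty\|\sqrt\rho\,w\|_2^2+\int_0^t\Big|\int(\rho-\bar\rho)\,b\cdot w\,dx\Big|.\tag{2.9}
$$

For $\phi\in C_c^\infty(\Omega)$, let $\phi_s=\phi\circ\bar X_t\circ\bar X_s^{-1}$. This function is transported by $\bar u$, so the continuity equations give

$$
\int(\rho-\bar\rho)(t)\,\phi=\int(\rho_0-\bar\rho_0)\,\phi\circ\bar X_t+\int_0^t\!\!\int\rho w\cdot\nabla\phi_s\,dx\,ds .\tag{2.10}
$$

Moreover $\|\nabla\phi_s\|_{3/2}\le\bar C\|\nabla\phi\|_{3/2}$. By density, for almost every $t$ we may take $\phi=b(t)\cdot w(t)$. Then

$$
\|\nabla\phi\|_{3/2}\le C\gamma(t)\|\nabla w(t)\|_2,\qquad \gamma:=\|\nabla b\|_2+\|b\|_6,\qquad \sqrt t\,\gamma\in L^2(0,T).
$$

Let $Y(t)=\operatorname{ess\,sup}_{[0,t]}\|\sqrt\rho\,w\|_2^2+\int_0^t\|\nabla w\|_2^2$. Since $\|\rho w\|_3\le C\|\sqrt\rho\,w\|_2^{1/2}\|\nabla w\|_2^{1/2}$, we have $\int_0^t\|\rho w\|_3\le Ct^{3/4}Y(t)^{1/2}$. Hence

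$$
\Big|\int(\rho-\bar\rho)\,b\cdot w\,dx\Big|\le\bar C\Big(\|\rho_0-\bar\rho_0\|_3\|b\|_2+t^{3/4}\gamma\,Y^{1/2}\Big)\|\nabla w\|_2 .
$$

The first term in parentheses vanishes in case 1. In case 2, $b\in L^2L^2$. Thus (2.9) gives

$$
Y(t)\le\bar C\big(\|w_0\|_2^2+\|\rho_0-\bar\rho_0\|_3^2\big)+\bar C\int_0^t\big(\|\nabla\bar u\|_\infty+s^{3/2}\gamma^2\big)Y\,ds .
$$

Gronwall's lemma proves 2. In case 1 it gives $w=0$, and then (2.10) gives $\rho=\bar\rho$. $\square$

Every datum in $\mathcal D\times V$ therefore has a unique maximal strong solution, defined on an interval $[0,T_{\max})$. Restarting Lemma 2.1 at positive times gives the following facts.

**(C1)** If $T_{\max}<\infty$, then $N(t)\to\infty$ as $t\uparrow T_{\max}$.

**(C2)** Suppose $A\ge\max\{1,\|\nabla u_0\|_2\}$ and $N\le A$ on $(0,T]$. Then the solution extends to $T+\tau_A$ with $N\le2A$. For $t\le T$,

$$
H(t)\le CA\min\{t,\tau_A\}^{-1/2},\qquad \|u(t)\|_\infty\le CA\min\{t,\tau_A\}^{-1/4}.
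$$

Also $\int_0^T(tR^2+\|\nabla u\|_\infty)\,dt\le C(A,T)$. These bounds are uniform in $\rho_0\in\mathcal D$.

**Lemma 2.4 (eventual regularity).** There is $T_1>1$, depending only on $\Omega,M,f$ and an upper bound for $\mathcal E$, with the following property. If $T_{\max}>T_1$, then $T_{\max}=\infty$ and $N^2\le2$ on $[T_1,\infty)$.

*Proof.* Choose $T_f\ge1$ with $f=0$ for $t\ge T_f$. For such $t$, (2.7) gives $(N^2)'\le C_0N^6$. Set $\mu=\min\{1,(8C_0\mathcal E)^{-1}\}$ and $T_1=T_f+\mathcal E/\mu$.

By (2.5), $N(s)^2\le\mu$ for some $s\in[T_f,T_1]$. As long as $N^2\le2\mu$ after time $s$, we have

$$
N^2\le\mu+4C_0\mu^2\mathcal E\le3\mu/2 .
$$

Continuity and (C1) finish the proof. $\square$

## 3. Weak-$*$ continuity in the initial density

**Proposition 3.1.** Let $\rho_0^n,\rho_0\in\mathcal D$ with $\rho_0^n\overset*\rightharpoonup\rho_0$ in $L^\infty$, and let $u_0^n\to u_0$ in $V$. Let $T<T_{\max}(\rho_0,u_0)$. Then $T<T_{\max}(\rho_0^n,u_0^n)$ for large $n$, and the following convergences are locally uniform:

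$$
u^n\to u\ \text{ on }(0,T]\times\overline\Omega,\qquad X^n\to X\ \text{ on }[0,T]\times\overline\Omega,\qquad N_n\to N\ \text{ on }(0,T].\tag{3.1}
$$

*Proof. Step 1.* Suppose that the solutions $u^n$ exist on some interval $[0,T']$, with $N_n$ uniformly bounded there. We show that $T'<T_{\max}(\rho_0,u_0)$ and that (3.1) holds with $T'$ in place of $T$.

By (C2), for each $s>0$ the sequence $u^n$ is bounded in $L^\infty(s,T';W^{1,6})$, and $u^n_t$ is bounded in $L^2(s,T';L^6)$. A subsequence therefore converges locally uniformly on $(0,T']\times\overline\Omega$ to a field $v$.

We also have $\|u^n(t)\|_\infty\le C't^{-1/4}$ and $\int_0^{T'}\|\nabla u^n\|_\infty\le C'$, uniformly in $n$. The limit inherits these bounds. By Arzelà–Ascoli and uniqueness for the ODE, the flows $X^n$ converge locally uniformly to the flow $X^v$ of $v$. For $\phi\in C_c(\Omega)$,

$$
\int\rho^n(t)\phi=\int\rho_0^n\,\phi\circ X_t^n\longrightarrow\int\rho_0\,\phi\circ X_t^v .
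$$

Thus $\rho^n(t)\overset*\rightharpoonup\varrho(t):=\rho_0\circ(X_t^v)^{-1}$ for each $t$.

These convergences suffice to pass to the limit in the weak formulation and in the right side of (2.4). Both terms on the left of (2.4) are lower semicontinuous, and (2.3) gives $v\in L^\infty V$. So $(\varrho,v)$ is a weak solution with data $(\rho_0,u_0)$ and with $\|\nabla v\|_2$ bounded. By Proposition 2.3 and (C1), $T'<T_{\max}(\rho_0,u_0)$ and $(\varrho,v)=(\rho,u)$.

Both $u^n$ and $u$ satisfy the energy equality. Lower semicontinuity of its two left-hand terms therefore forces $\int_0^{T'}N_n^2\to\int_0^{T'}N^2$. Hence $\nabla u^n\to\nabla u$ strongly in $L^2L^2$. Since $|N_n'|\le R_n$, the functions $N_n$ are equicontinuous on each $[s,T']$, so they converge uniformly there. The limit is unique, so the whole sequence converges.

*Step 2.* Let $B=\max\{1,\sup_n\|\nabla u_0^n\|_2\}$ and $A=1+2B+\sup_{(0,T]}N$. Suppose that, along a subsequence, $N_n$ first reaches $A$ at a time $t_n\le T$. Then $t_n\ge\tau_B$, and we may assume $t_n\to t_\infty\in[\tau_B,T]$.

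By (C2), $N_n\le2A$ on $(0,t_\infty+\tau_A/2]$ for large $n$. Step 1 gives

$$
A=N_n(t_n)\to N(t_\infty)<A,
$$

a contradiction. So, by (C1), for large $n$ the solution $u^n$ exists on $[0,T]$ with $N_n\le A$. Step 1 now applies with $T'=T$. $\square$

Taking $T=T_1$ and using Lemma 2.4 gives openness in a weak topology.

**Corollary 3.2.** Let $(\rho_0,u_0)\in\mathcal G$. If $\rho_0^n\in\mathcal D$, $\rho_0^n\overset*\rightharpoonup\rho_0$ and $u_0^n\to u_0$ in $V$, then $(\rho_0^n,u_0^n)\in\mathcal G$ for all large $n$.

## 4. Choosing the density from the future of the flow

Fix $u_0\in V$. Let $B=\max\{1,\|\nabla u_0\|_2\}$ and $t_0=\tau_B$, and take $T_1$ from Lemma 2.4. For $\sigma\in\mathcal D$, denote by $u^\sigma$, $X^\sigma$, $N_\sigma$ and $T_{\max}(\sigma)$ the objects associated with the data $(\sigma,u_0)$. All these solutions exist on $[0,t_0]$, with $N_\sigma\le2B$ there.

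### 4.1. A fixed point lemma

We do not know that $u^\sigma$ exists up to $T_1$, so we stop observing it when it becomes large. Fix $A>2B$. Choose a continuous $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,A]$ and to $0$ on $[2A,\infty)$. For $t_0\le t<T_{\max}(\sigma)$, put

$$
\chi_\sigma(t)=\chi\Big(\max_{[t_0,t]}N_\sigma\Big).
$$

Given a continuous function $h:\overline\Omega\times\mathbb R^3\to[0,\infty)$, define

$$
h_\sigma(y)=\sup_{\substack{t_0\le t\le T_1\\ t<T_{\max}(\sigma)}}\chi_\sigma(t)\,h\big(X_t^\sigma(y),\,u^\sigma(t,X_t^\sigma(y))\big).\tag{4.1}
$$

The cutoff appears only in this definition. The field $u^\sigma$ always solves the unmodified system (INS).

**Lemma 4.1.** Let $\mathcal K\subset\mathcal D$ be nonempty, convex and weak-$*$ compact. Let $\Psi(y,s)$ be measurable in $y$ and continuous in $s$. If the map $\Phi(\sigma)=\Psi(\cdot,h_\sigma(\cdot))$ sends $\mathcal K$ into $\mathcal K$, then it has a fixed point.

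*Proof.* Since $L^1$ is separable, the weak-$*$ topology on $\mathcal K$ is metrizable. Let $\sigma_n\overset*\rightharpoonup\sigma$ in $\mathcal K$. We claim that $h_{\sigma_n}\to h_\sigma$ pointwise.

If $T_{\max}(\sigma)>T_1$, this follows from Proposition 3.1 with $T=T_1$.

Otherwise, (C1) provides $T\in(t_0,T_{\max}(\sigma))$ with $N_\sigma(T)>2A$. By Proposition 3.1, $N_{\sigma_n}(T)>2A$ for large $n$. All the cutoffs then vanish after time $T$, so the suprema in (4.1) may be taken over $[t_0,T]$. On that interval, (3.1) gives uniform convergence for each fixed $y$. This proves the claim.

By dominated convergence, $\Phi(\sigma_n)\overset*\rightharpoonup\Phi(\sigma)$. Thus $\Phi$ is continuous, and the Schauder–Tychonoff theorem applies. $\square$

### 4.2. Proof of Theorem 1

Let $\lambda\ge B$.

**Step 1: a conditional estimate.** Suppose a solution with data $(\sigma,u_0)$ satisfies

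$$
\rho|u|^2\le M\lambda^2\quad\text{a.e. on }[t_0,t]\times\Omega.\tag{4.2}
$$

Then $\|\sqrt\rho\,u\cdot\nabla u\|_2^2\le M\lambda^2N^2$ on that time interval. Integrating (2.6) and using (2.5), we get

$$
N(t)^2+\int_{t_0}^t\|\sqrt\rho\,\dot u\|_2^2\le C_1\lambda^2\mathcal E,\tag{4.3}
$$

where $C_1\ge4$ depends only on $\Omega,M,f$. Choose the cutoff level $A$ by

$$
A^2=2C_1\lambda^2\mathcal E .
$$

**Step 2: the fixed point.** Take $h(x,v)=|v|$ in (4.1). If $\chi_\sigma(t)>0$, then $N_\sigma\le2A$ on $(0,t]$. Since $t\ge t_0\ge\tau_{2A}$, (C2) gives

$$
h_\sigma\le C_2A^2\qquad\text{for every }\sigma\in\mathcal D .
$$

Define

$$
\kappa=\frac{M\lambda^2}{C_2^2A^4},\qquad \mathcal K=\{\sigma:\ \min\{\rho_0,\kappa\}\le\sigma\le\rho_0\},\qquad \Phi(\sigma)=\min\Big\{\rho_0,\frac{M\lambda^2}{h_\sigma^2}\Big\},
$$

with $\Phi(\sigma)=\rho_0$ where $h_\sigma=0$. The set $\mathcal K$ is convex, weak-$*$ compact and contained in $\mathcal D$, and $\Phi(\mathcal K)\subset\mathcal K$. Lemma 4.1 gives $\sigma\in\mathcal K$ with $\Phi(\sigma)=\sigma$. Let $(\rho,u)$ be the corresponding solution and $X$ its flow.

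**Step 3: this solution is global.** Let $t\in[t_0,T_1]$ with $t<T_{\max}(\sigma)$, and suppose $N\le A$ on $[t_0,t]$. Then $\chi_\sigma=1$ on $[t_0,t]$. For $s$ in this interval and almost every $y$,

$$
(\rho|u|^2)(s,X_s(y))=\sigma(y)\,|u(s,X_s(y))|^2\le\sigma(y)\,h_\sigma(y)^2\le M\lambda^2 .
$$

So (4.2) holds, and (4.3) improves the assumed bound to $N^2\le A^2/2$.

By continuity and (C1), $T_{\max}(\sigma)>T_1$, and (4.3) holds on all of $[t_0,T_1]$. By Lemma 2.4, the solution is global and $\sup_{t>0}N\le A$.

**Step 4: few particles are modified.** Put

$$
v(t,y)=|u(t,X_t(y))|,\qquad S(y)=\max_{t_0\le t\le T_1}v(t,y).
$$

Since $\chi_\sigma\equiv1$ on $[t_0,T_1]$, we have $h_\sigma=S$. On the modified set $E=\{\sigma<\rho_0\}$, the fixed point equation and $\rho_0\le M$ give

$$
\sqrt\sigma\,S=\sqrt M\,\lambda,\qquad S>\lambda .\tag{4.4}
$$

First discard $E_0=\{y:v(t_0,y)>\lambda/2\}$. By Chebyshev's inequality, $|E_0|\le CB^6\lambda^{-6}$.

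For almost every $y\in E\setminus E_0$, the function $t\mapsto(v^2-\lambda^2/4)_+$ is absolutely continuous. It vanishes at $t_0$ and reaches the value $S^2-\lambda^2/4\ge\frac34S^2$. Multiply by $\sqrt{\sigma(y)}$, which does not depend on time, and use (4.4):

$$
\frac34\sqrt M\,\lambda^2\le\frac34\sqrt\sigma\,S^2\le2\int_{t_0}^{T_1}\Big(\mathbf 1_{\{|u|>\lambda/2\}}\,|u|\,\sqrt\rho\,|\dot u|\Big)(t,X_t(y))\,dt .
$$

Integrate in $y$. Since $X_t$ preserves measure, the Cauchy–Schwarz inequality gives

$$
\lambda^2|E\setminus E_0|\le C\Big(\int_{t_0}^{T_1}\!\!\int_{\{|u|>\lambda/2\}}|u|^2\Big)^{1/2}\Big(\int_{t_0}^{T_1}\|\sqrt\rho\,\dot u\|_2^2\Big)^{1/2}.
$$

By (4.3), the second factor is at most $C\lambda\mathcal E^{1/2}$. For the first factor,

$$
\int_{t_0}^{T_1}\!\!\int_{\{|u|>\lambda/2\}}|u|^2\le\frac{16}{\lambda^4}\int_{t_0}^{T_1}\|u\|_6^6\le\frac{CA^4}{\lambda^4}\int_{t_0}^{T_1}N^2\le C\mathcal E^3 .
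$$

Consequently

$$
|E|\le\frac{C\mathcal E^2}{\lambda}+\frac{CB^6}{\lambda^6}\le\frac{C_3(\mathcal E^2+B)}{\lambda},
$$

where we may assume $C_3\ge1$.

Take $\lambda=C_3(\mathcal E^2+B)/\varepsilon$ and $\tilde\rho_0=\sigma$. Then $|E|\le\varepsilon$. Moreover, for a suitable $K$,

$$
A=(2C_1\mathcal E)^{1/2}\lambda\le K/\varepsilon,\qquad \kappa=c\,\lambda^{-2}\mathcal E^{-2}\ge\varepsilon^2/K.\qquad\square
$$

## 5. Generic regularity and uniqueness

### Proof of Theorem 2

**Part 1.** Openness follows from Corollary 3.2. Density in each slice, and hence in the product, follows from Theorem 1, because $\|\tilde\rho_0-\rho_0\|_1\le M\varepsilon$.

**Part 2.** Let $\{v_j\}$ be a countable dense subset of $V$. By part 1 and Baire's theorem, $\bigcap_j\{\rho_0:(\rho_0,v_j)\in\mathcal G\}$ is a dense $G_\delta$ in $\mathcal D$. For each density in it, the set of good velocities is open and contains every $v_j$.

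**Part 3.** Assume $\varepsilon\le1$ and apply Theorem 1 with $\varepsilon/2$. Write $\tilde\rho_0=(1-\vartheta)\rho_0$, where $0\le\vartheta\le\mathbf 1_E$ and $|E|\le\varepsilon/2$.

Choose an open set $U$ with $E\subset U\subset\Omega$ and $|U|<\varepsilon$. There are $\zeta_n\in C_c^\infty(U)$ with $0\le\zeta_n<1$ and $\zeta_n\to\vartheta$ in $L^1$. By Corollary 3.2, $\zeta=\zeta_n$ works for large $n$.

**Part 4.** Consider the open cubes $q$ of the grid of side $1/n$ that lie in $\Omega\cap B(0,n)$. By Vitali's covering theorem, each $q$ contains finitely many disjoint closed balls of total volume $(1-1/n)\int_q\vartheta$. Let $F_n$ be the union of all these balls.

Then $|F_n|\le\varepsilon/2$. Testing against continuous compactly supported functions shows that $\mathbf 1_{F_n}\overset*\rightharpoonup\vartheta$. The densities $\rho_0\mathbf 1_{\Omega\setminus F_n}$ therefore belong to $\mathcal D$ and converge weak-$*$ to $\tilde\rho_0$. Corollary 3.2 finishes the proof. $\square$

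### Proof of Theorem 3

We use a Baire argument of the type used by Lions [L] for the two-dimensional Euler equations. The new input is the density of globally regular data.

Let $\mathcal G_+$ be the set of data in $\mathcal G$ whose density is bounded away from zero. For $\rho_0\in\mathcal D$, we have $\max\{\rho_0,\delta\}\to\rho_0$ in $\mathcal D$ as $\delta\downarrow0$. Theorem 1 preserves strict positivity of the lower bound, and $V$ is dense in $L^2_\sigma$. So $\mathcal G_+$ is dense in $\mathcal D\times L^2_\sigma$.

Fix an integer $k\ge1$. We use Proposition 2.3(2) and the inequality $\|\rho_0-\bar\rho_0\|_3^3\le M^2\|\rho_0-\bar\rho_0\|_1$. They show that each $(\bar\rho_0,\bar u_0)\in\mathcal G_+$ has an open neighbourhood such that every global weak solution with data in it satisfies

$$
\|\nabla(u-\bar u)\|_{L^2(0,k;L^2)}<1/k .
$$

Let $\mathcal U_k$ be the union of these neighbourhoods. It is open and dense, so $\bigcap_k\mathcal U_k$ is a dense $G_\delta$.

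Two global weak solutions with the same data in this set satisfy $\|\nabla(u^1-u^2)\|_{L^2(0,k;L^2)}<2/k$ for every $k$. Hence $u^1=u^2$. Their densities are bounded solutions of the same transport equation, with a solenoidal velocity in $L^2_{\rm loc}([0,\infty);H_0^1)$. They coincide by the DiPerna–Lions uniqueness theorem [DL]. $\square$

## 6. Axisymmetric flows without swirl

We now work under the assumptions of Theorem 4, and constants may also depend on $m$.

By uniqueness, solutions inherit invariance under rotations about the axis and reflections in planes containing it. So for every initial density in $\mathcal A$,

$$
u=u^re_r+u^ze_z,\qquad \boldsymbol\omega:=\operatorname{curl}u=\omega e_\theta .
$$

Put $\Gamma=\omega/r$. Since $|\nabla\boldsymbol\omega|^2=|\nabla\omega|^2+\Gamma^2$, we have $\|\Gamma\|_2+\|\nabla\omega\|_2\le CH$. Also $|u^r/r|\le|\nabla u|$.

The next lemma is a quantitative form of the continuation criterion in [AZ, Theorem 1.1(1)]. We give a short proof.

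**Lemma 6.1.** For each $\Lambda\ge1$ there is $A_\Lambda$, depending only on $\Lambda,m,M$ and $\|u_0\|_{H^1}$, with the following property. If the solution with data $(\sigma,u_0)$, $\sigma\in\mathcal A$, satisfies $|\rho-\rho_*|\le\Lambda r$ on $[t_0,t]\times\mathbb R^3$, then $N\le A_\Lambda$ on $[t_0,t]$.

*Proof. The nonlinear term.* For $a(r,z)\ge0$,

$$
\iint a^2\,dr\,dz\le\Big(\int\sup_ra\,dz\Big)\Big(\int\sup_za\,dr\Big).
$$

Apply this to $a=r|u|^2$ and to $a=\omega^2$. Bound each supremum by integrating a derivative to infinity; for example, $r|u|^2\le2\int_r^\infty|u||\partial_ru|\,s\,ds$. This gives

$$
\int r|u|^4\,dx\le C\|u\|_2^2N^2,\qquad \int\frac{\omega^4}r\,dx\le C\Big(\int|\Gamma||\nabla\omega|\,dx\Big)^2\le C\|\Gamma\|_2^2H^2 .
$$

As in [AZ], we use that $1/r$ is a Muckenhoupt $A_4$ weight on $\mathbb R^3$. The weighted Calderón–Zygmund inequality [Gr] gives $\int|\nabla u|^4r^{-1}\le C\int\omega^4r^{-1}$. By Cauchy–Schwarz,

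$$
\|u\cdot\nabla u\|_2^2\le C\|u\|_2\,N\,\|\Gamma\|_2\,H .
$$

Insert this in (2.6), absorb $H$, and use $\rho\ge m$ and (2.5). For $s\in[t_0,t]$ we obtain

$$
N(s)^2+c\int_{t_0}^s\|\dot u\|_2^2\le4B^2+C\mathcal E\int_{t_0}^sN^2\|\Gamma\|_2^2 .\tag{6.1}
$$

*The estimate for $\Gamma$.* Write the momentum equation as $\rho_*\dot u-\Delta u+\nabla p=F$, where $F=(\rho_*-\rho)\dot u$. Then $|F|\le\Lambda r|\dot u|$, and

$$
\rho_*\Big(\partial_t\boldsymbol\omega+u\cdot\nabla\boldsymbol\omega-\frac{u^r}r\boldsymbol\omega\Big)-\Delta\boldsymbol\omega=\operatorname{curl}F .
$$

Let $g=(r^2+\delta^2)^{-1/2}$ and $G=g\omega$, and test this equation with $g^2\boldsymbol\omega\in H^1$. Note that $g'=-rg^3$ and $1-r^2g^2=\delta^2g^2$. The viscous term equals

$$
\int\Big(|\nabla G|^2+\frac{1-r^4g^4}{r^2}G^2\Big)\ \ge\ D^2:=\int\Big(|\nabla G|^2+\frac{\delta^2g^2}{r^2}G^2\Big).
$$

For the force term,

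$$
r\,|\operatorname{curl}(gGe_\theta)|\le rg|\nabla G|+\delta^2g^3|G|\le|\nabla G|+\frac{\delta g}r|G| ,
$$

so it is at most $2\Lambda\|\dot u\|_2D\le D^2+\Lambda^2\|\dot u\|_2^2$. Therefore

$$
\frac{\rho_*}2\frac d{dt}\|G\|_2^2\le\rho_*\int\frac{u^r}r\,\delta^2g^2G^2+\Lambda^2\|\dot u\|_2^2 .
$$

Integrate in time and let $\delta\to0$. The first term on the right tends to zero by dominated convergence, because $\nabla u\in L^1L^\infty$ and $\Gamma\in L^\infty(t_0,t;L^2)$. Thus

$$
\|\Gamma(s)\|_2^2\le\|\Gamma(t_0)\|_2^2+C\Lambda^2\int_{t_0}^s\|\dot u\|_2^2 .\tag{6.2}
$$

By (2.8), $\|\Gamma(t_0)\|_2\le CB^3$. Combine (6.1) and (6.2), and apply Gronwall's lemma with $\int N^2\le\mathcal E$:

$$
\|\Gamma(s)\|_2^2\le C(B^6+\Lambda^2B^2)\exp(C\Lambda^2\mathcal E^2).
$$

Now (6.1) bounds $N$. $\square$

### Proof of Theorem 4

**Part 1.** Fix $\Lambda>1$. Use the construction of Section 4.1 with $A=A_\Lambda+2B+1$ and $h(x,v)=e^{-r(x)}$. Put $r_\sigma=-\log h_\sigma\ge0$, and define

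$$
\Phi(\sigma)=\rho_*+\operatorname{sgn}(\rho_0-\rho_*)\,\min\{|\rho_0-\rho_*|,\ \Lambda r_\sigma\}.
$$

For $\sigma\in\mathcal A$, the function $\Phi(\sigma)$ is axisymmetric and lies between $\rho_0$ and $\rho_*$. So $\Phi$ maps the convex weak-$*$ compact set $\mathcal A$ into itself. Lemma 4.1 gives a fixed point $\sigma$.

Let $t\le T_1$, and suppose that the corresponding solution satisfies $N\le A$ on $[t_0,t]$. Then $r_\sigma(y)\le r(X_s(y))$ for $s\in[t_0,t]$. Hence $|\rho-\rho_*|\le\Lambda r$ on that time interval, and Lemma 6.1 gives $N\le A_\Lambda<A$. As in Step 3 of Section 4.2, the solution is global, and

$$
r_\sigma(y)=\min_{t_0\le t\le T_1}r(X_t(y)).
$$

If $\sigma(y)\ne\rho_0(y)$, then $|\rho_0(y)-\rho_*|>\Lambda r_\sigma(y)$. So $y$ belongs to one of the sets

$$
E_1=\{|\rho_0-\rho_*|>\sqrt\Lambda\,r\},\qquad E_2=\{r_\sigma<r/\sqrt\Lambda\}.
$$

For large $\Lambda$, the set $E_1$ lies in a fixed ball and in $\{r<M/\sqrt\Lambda\}$. Hence $|E_1|\to0$ as $\Lambda\to\infty$.

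Off the axis, $\frac d{dt}\log r(X_t)=(u^r/r)(t,X_t)$. For almost every $y\in E_2$ it follows that

$$
\frac12\log\Lambda\le\int_0^{T_1}|\nabla u|(t,X_t(y))\,dt .
$$

Square this and integrate in $y$. By (2.5),

$$
|E_2|\le\frac{4T_1\mathcal E}{(\log\Lambda)^2}.
$$

Neither $T_1$ nor $\mathcal E$ depends on $\Lambda$. So $\tilde\rho_0=\sigma$ has the required properties once $\Lambda$ is large.

**Part 2.** Densities equal to $\rho_*$ outside a ball are dense in $\mathcal A$ for the $L^1_{\rm loc}$ topology, so part 1 gives density. In $\mathcal A$, convergence in $L^1_{\rm loc}$ implies weak-$*$ convergence, so Corollary 3.2 gives openness. $\square$
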